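\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\XM}{{\mathbb X}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\SU}{{\rm SU}(2)}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\vspace{.2cm}}

\title{Sharp plateau transitions in the spin quantum Hall effect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
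The phase diagram at the Fermi level is determined for a two-dimensional Bogoliubov-de Gennes Hamiltonian in Class C with an i.i.d.\ matrix potential and no spectral gap. For all values of the coupling except two, the Fermi level lies in an interval of exponential dynamical localization. The index of the Fredholm operator attached to the Fermi projection is $\pm2$ between these two couplings and $0$ outside. At the two couplings wave packets spread, and the localization length at the Fermi level is equal to the correlation length of bond percolation on $\ZM^2$. The spin quantum Hall plateaux are thus separated by single points. The proof combines the known relation between $\SU$ networks and percolation hulls with a fractional moment criterion for absorbing boundary conditions and a flux tube argument.
\end{abstract}

\section{Overview}
\label{sec-overview}

The plateaux of the quantum Hall effect are a consequence of Anderson localization. If the Fermi level lies in a region of dynamical localization and $P$ is the Fermi projection, then
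\begin{equation}
\label{eq-T}
T\;=\;PFP\;,\qquad
F\;=\;\frac{(X_1-\frac12)+\imath(X_2-\frac12)}{|(X_1-\frac12)+\imath(X_2-\frac12)|}\;,
\end{equation}
is a Fredholm operator on the range of $P$, and its index is the Hall conductance \cite{BES,AG}. De Nittis and Schulz-Baldes \cite{DS} used this operator to label the strong phases in all symmetry classes, and computed its index by flux insertion when there is a spectral gap. In Class C they found the index to be even. It is then the spin Hall conductance of a superconductor, see also \cite{DS2}.

Index theory forces localization to break down somewhere between two different plateaux \cite{BES,GKS,PRR}. It does not say how large the exceptional set is. In Classes A and C this set is expected to consist of isolated critical points, at which the localization length diverges with a universal exponent. The standard localization proofs, however, work at band edges, at strong disorder, or far from the transition of a network model \cite{AW,DDS,ABJ}. They leave an interval of unknown nature between the plateaux.

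This paper closes that interval for a model in Class C. The Hamiltonian $H_\lambda=\imath\lambda J+V$ acts on $\ell^2(\ZM^2)\otimes\CM^8$. Here $\imath J$ is a nearest neighbor hopping term and $V$ is an i.i.d.\ matrix potential, the Cayley transform of a random unitary (Section~\ref{sec-model}). Its spectrum is almost surely all of $\RM$. Set
\begin{equation}
\label{eq-p}
p(\lambda)\;=\;\frac{4\lambda^2}{(1+\lambda^2)^2}\;,\qquad
\lambda_\pm\;=\;\sqrt2\pm1\;,
\end{equation}
so that $p(\lambda)=\frac12$ precisely for $\lambda=\lambda_\pm$. The results can be stated together as follows, see also Table~\ref{table1}.

\vspace{.2cm}

\noindent{\bf Phase Diagram} {\it For every $\lambda\geq0$ other than $\lambda_\pm$, the Hamiltonian $H_\lambda$ has exponential dynamical localization in an interval around the Fermi level $0$. Almost surely $|\Ind(T)|=2$ for $\lambda_-<\lambda<\lambda_+$, and $\Ind(T)=0$ for $\lambda<\lambda_-$ and $\lambda>\lambda_+$. For $\lambda=\lambda_\pm$, dynamical localization fails in every interval around $0$. For all $\lambda>0$, the mean square localization length at the Fermi level equals the correlation length $\xi(p(\lambda))$ of bond percolation on $\ZM^2$.}

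\vspace{.2cm}

\begin{table}
\begin{center}
\begin{tabular}{|c|c||c|c|c|}
\hline
coupling & $p(\lambda)$ & near the Fermi level & $\Ind(T)$ & localization length\\
\hline\hline
$0\leq\lambda<\lambda_-$ & $<\frac12$ & localized & $0$ & finite\\
$\lambda=\lambda_-$ & $\frac12$ & delocalized & & $\infty$\\
$\lambda_-<\lambda<\lambda_+$ & $>\frac12$ & localized & $\pm2$ & finite\\
$\lambda=\lambda_+$ & $\frac12$ & delocalized & & $\infty$\\
$\lambda>\lambda_+$ & $<\frac12$ & localized & $0$ & finite\\
\hline
\end{tabular}
\end{center}
\caption{{\it Phases of $H_\lambda$. The sign of the index is the same on the whole middle interval and is a matter of orientation.}\label{table1}}
\end{table}

This picture was predicted in the physics literature. Behind $H_\lambda$ lies the $\SU$ version \cite{KHAC} of the Chalker-Coddington network \cite{CC}. Gruzberg, Ludwig and Read \cite{GLR} discovered that its mean density of states and mean conductance are expectations over percolation hulls, and they inferred the critical point and the exponents. Further derivations are due to Beamond, Cardy and Chalker \cite{BCC} and to Mirlin, Evers and Mildenberger \cite{MEM}, and Cardy \cite{Car} gave a rigorous one for general graphs. Recent numerics can be found in \cite{TNKS}. The percolation identity, Proposition~\ref{prop-perc} below, belongs to these authors. A short proof is included because the identity is needed in a specific form.

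The identity controls the size of the Green function at a single real energy, the particle-hole symmetric one. At any other real energy it computes the mean of an oscillating determinant, which gives no upper bound. By itself it therefore yields neither the spectral type, nor bounds on the dynamics, nor the index. To my knowledge these have not been derived before for this network. They are obtained in the following steps.

\begin{itemize}
\item The disorder respects the particle-hole symmetry and has no sign, so the usual monotone spectral averaging is not available. Section~\ref{sec-apriori} replaces it by averages over $\SU$.

\item Section~\ref{sec-gap} opens a mobility gap for every $p\neq\frac12$ (Theorems~\ref{theo-FM} and \ref{theo-DL}), both for $H_\lambda$ and for the unitary network of \cite{KHAC}. Up to logarithms, its width is at least $\xi^{-1}\chi^{-1/2}$, where $\chi$ is the mean length of a hull. With the expected percolation exponents this is $\xi^{-7/4}$, the energy scale predicted in \cite{GLR}. The mobility gap is stable under a class of perturbations which break the particle-hole symmetry.

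\item Section~\ref{sec-index} identifies the plateau values (Theorem~\ref{theo-index}). At $\lambda=1$ the Fermi projection turns out to decay uniformly in the disorder. This reduces the computation to a gapped periodic operator, to which the flux tube argument of \cite{DS} applies.

\item Section~\ref{sec-critical} computes the localization length and proves delocalization at $\lambda_\pm$ (Theorems~\ref{theo-length} and \ref{theo-deloc}).
\end{itemize}

The analytic tools are adapted from the fractional moment method \cite{AM,Gra,ASFH,HJS}, with one use of independent shells as in multiscale analysis \cite{FS}. The percolation input is classical and is collected in Appendix~\ref{sec-hulls}.

The scope of the result should be stated as well. The proof depends on the Haar distribution of the disorder and concerns energies near the Fermi level. It does not show that the integer quantum Hall transition in Class A occurs at a single point. The critical exponent of the localization length is shown to be that of percolation, but its value $\frac43$ is not proved here.

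\section{The Hamiltonian and its network}
\label{sec-model}

\subsection{Definition of the model}

The set of sites is $\XM=\ZM^2\times\ZM_4$ and the Hilbert space is $\Hh=\ell^2(\XM)\otimes\CM^2$. A site $x=(n,j)$ is said to lie in the cell $n$. The position operators $X_1,X_2$ act on the cell index, and $|x-y|$ is the distance of the cells in the maximum norm. With $d_0=e_1$, $d_1=e_2$, $d_2=-e_1$ and $d_3=-e_2$, set
$$
x^+\;=\;(n,j+1)\;,\qquad \bar x\;=\;(n+d_j,j+2)\;.
$$
The pairs $\{x,\bar x\}$ are identified with the bonds of $\ZM^2$. Let $(g_x)_{x\in\XM}$ be independent Haar distributed elements of $\SU$, and let $\EE$ denote their average. Define
$$
Z|x\rangle=|x^+\rangle\;,\qquad
J|x\rangle=\epsilon_x|\bar x\rangle\;,\qquad
g=\sum_{x}|x\rangle\langle x|\otimes g_x\;,\qquad W=Zg\;,
$$
where $\epsilon_{(n,j)}=1$ for $j=0,1$ and $\epsilon_{(n,j)}=-1$ for $j=2,3$. Then $J^*=-J$ and $J^2=-\one$.

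The unitary $W$ is a direct sum over cells. It has the eigenvalue $-1$ on the cell $n$ only if the holonomy $g_{(n,3)}g_{(n,2)}g_{(n,1)}g_{(n,0)}$ equals $\one$, which has probability zero. Hence
$$
V\;=\;\imath\,(W-\one)(W+\one)^{-1}\;,\qquad H_\lambda\;=\;\imath\lambda J+V\;,\qquad\lambda\geq0\;,
$$
are almost surely self-adjoint, with the finitely supported vectors as a core. The potential $V$ is a direct sum of i.i.d.\ $8\times8$ matrices. It is unbounded, as in the Lloyd model. The matrix $K=\binom{0\;-1}{1\;\;\;0}$ satisfies $K^*\overline uK=u$ for $u\in\SU$. Thus $K^*\overline{H_\lambda}K=-H_\lambda$ and $K^2=-\one$, which is the odd particle-hole symmetry defining Class C.

For an operator $Y$, let $Y(x,y)$ be its $2\times2$ block between two sites and $Y(n,m)$ its $8\times8$ block between two cells. For $\Lambda,\Lambda'\subset\XM$ write $Y_{\Lambda\Lambda'}=\Pi_\Lambda Y\Pi_{\Lambda'}$, where $\Pi_\Lambda$ projects on the sites in $\Lambda$. The operator $Y$ has {\it range one} if $Y(x,y)=0$ for $|x-y|>1$.

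A {\it perturbation} is a bounded self-adjoint operator $B$, independent of $g$, with $B(x,y)=0$ unless $y\in\{x,\bar x\}$. Examples are a shift of the Fermi level, a scalar potential and a change of $\lambda$. The first two break the particle-hole symmetry. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Reduction to a network}

\begin{proposi}
\label{prop-cayley}
Let $\eta=\Im m\,z>0$ and $G(z)=(H_\lambda+B-z)^{-1}$. Set
$$
A=\imath\lambda J+B-z\;,\qquad G_0=(A-\imath)^{-1}\;,\qquad R=-\one-2\imath G_0\;,\qquad S=RZ\;.
$$
{\rm (i)} $S$ has range one and $1-\|S\|^2\geq4\eta\,\|A-\imath\|^{-2}$. With $\Gamma=(g^*-S)^{-1}$, one has
\begin{equation}
\label{eq-GGamma}
G(z)\;=\;G_0-2\imath\,G_0\,Z\,\Gamma\,G_0\;.
\end{equation}
{\rm (ii)} If $B=0$ and $z=\imath\eta$, then $R=a+bJ$ where
\begin{equation}
\label{eq-ab}
a=\frac{1-\eta^2-\lambda^2}{(1+\eta)^2+\lambda^2}\;,\qquad b=\frac{2\lambda}{(1+\eta)^2+\lambda^2}\;.
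\end{equation}
{\rm (iii)} For $\theta=2\arctan\lambda$, one has $\sin^2\theta=p(\lambda)$ and $\|S-e^{\theta J}Z\|\leq2\|B-z\|$.
\end{proposi}

\proof The operators $A$, $G_0$ and $R$ are direct sums over bonds, and $\|G_0\|\leq1$. From $R=-(A+\imath)G_0$ one finds $\one-R^*R=4\eta\,G_0^*G_0$, which gives the bound on $\|S\|$. On the domain of $V$,
\begin{equation}
\label{eq-factor}
(\one+W)(H_\lambda+B-z)\;=\;(A-\imath)+W(A+\imath)\;=\;(\one-WR)(A-\imath)\;.
\end{equation}
Thus $G(z)=G_0(\one-WR)^{-1}(\one+W)$. Inserting $\one+W=(\one-WR)-2\imath WG_0$ and $(\one-WR)^{-1}W=Z\Gamma$ proves \eqref{eq-GGamma}.

In the situation of (ii), $R=(1-\eta+\lambda J)(1+\eta-\lambda J)^{-1}$, and $J^2=-\one$ leads to \eqref{eq-ab}. At $\eta=0$ this equals $e^{\theta J}$. The resolvent identity for $G_0$ now gives (iii).
\qed

Two consequences will be used repeatedly. First, for $\lambda>0$ one can write $a+bJ=\rho\,e^{\theta_\eta J}$ with
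\begin{equation}
\label{eq-peta}
\rho^2=\frac{(1-\eta)^2+\lambda^2}{(1+\eta)^2+\lambda^2}\;,\qquad
p_\eta=\sin^2\theta_\eta=\frac{4\lambda^2}{(1-\eta^2-\lambda^2)^2+4\lambda^2}\;.
\end{equation}
Second, $G_0$ and $G_0^{-1}$ both have range one. Hence for $|z|\leq1$, $\|B\|\leq1$ and $|x-y|\geq2$,
\begin{equation}
\label{eq-compare}
\|G(z)(x,y)\|\leq C\sum\|\Gamma(x',y')\|\;,\qquad
\|\Gamma(x,y)\|\leq C_\lambda\sum\|G(z)(x',y')\|\;,
\end{equation}
where the sums run over $|x'-x|\leq1$ and $|y'-y|\leq1$. The first bound also holds for $|x-y|\leq1$ if $1$ is added on its r.h.s.

The unitary $U=g\,e^{\theta J}Z$ is the network of \cite{KHAC,GLR}. Its links are the sites in $\XM$ and its nodes are the bonds of $\ZM^2$.

\begin{proposi}
\label{prop-spec}
The spectrum of $H_\lambda$ is almost surely $\RM$.
\end{proposi}

\proof It suffices to treat a fixed rational $E$. As $z\to E$, the operator $S$ converges to a translation invariant unitary $S_E$ which acts trivially on $\CM^2$. If $E$ is not in the spectrum of $H_\lambda$, then $\Gamma$ stays bounded by \eqref{eq-GGamma}, so that $g^*-S_E$ is bounded from below. Pick $e^{\imath\varphi}$ in the spectrum of $S_E$. Almost surely there are arbitrarily large boxes on which all $g_x^*$ are arbitrarily close to ${\rm diag}(e^{\imath\varphi},e^{-\imath\varphi})$. Translating a finitely supported Weyl sequence of $S_E$ into these boxes shows that $g^*-S_E$ is not bounded from below.
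\qed

\section{Averages over $\SU$}
\label{sec-averages}

\subsection{A priori bounds}
\label{sec-apriori}

In this section $S$ is any non-random operator with $\|S\|<1$, and $\Gamma=(g^*-S)^{-1}$. For $\Lambda\subset\XM$, let $\Gamma^\Lambda$ be the inverse of $(g^*-S)_{\Lambda\Lambda}$ on $\Pi_\Lambda\Hh$, extended by $0$. This is an absorbing boundary condition. As $\|S_{\Lambda\Lambda}\|<1$, the statements below also hold with $\Gamma^\Lambda$ in place of $\Gamma$.

For $\Sigma\subset\XM$ set $M^\Sigma=\Pi_\Sigma(S+S\,\Gamma^{\Sigma^c}S)\Pi_\Sigma$. The Schur complement formulas read
\begin{equation}
\label{eq-schur}
\Gamma_{\Sigma\Sigma}=(g^*_{\Sigma\Sigma}-M^\Sigma)^{-1}\,,\quad
\Gamma_{\Sigma\Sigma^c}=\Gamma_{\Sigma\Sigma}S\,\Gamma^{\Sigma^c}\,,\quad
\Gamma_{\Sigma^c\Sigma^c}=\Gamma^{\Sigma^c}+\Gamma^{\Sigma^c}S\,\Gamma_{\Sigma\Sigma}S\,\Gamma^{\Sigma^c}\,.
\end{equation}
The operator $M^\Sigma$ does not depend on the $g_x$ with $x\in\Sigma$. Moreover,
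\begin{equation}
\label{eq-contr}
\|M^\Sigma\|\leq\|S\|\;,\qquad\mbox{and hence}\qquad\|(\Gamma_{\Sigma\Sigma})^{-1}\|\leq2\;.
\end{equation}
Indeed, for $v\in\Pi_\Sigma\Hh$ and $w=\Gamma^{\Sigma^c}Sv$ one has $S(v+w)=M^\Sigma v+g^*w$. Taking norms gives $\|M^\Sigma v\|^2+\|w\|^2\leq\|S\|^2(\|v\|^2+\|w\|^2)$.

For $x\neq y$, inverting the $2\times2$ block matrix in the case $\Sigma=\{x,y\}$ shows that
\begin{equation}
\label{eq-twosite}
\Gamma(x,y)\;=\;(g_x^*-M^{\{x\}})^{-1}\;t\;(g_y^*-t')^{-1}\;.
\end{equation}
Here $t=M^{\{x,y\}}(x,y)$ and $t'=M^{\{x,y\}}(y,y)$ are strict contractions which depend neither on $g_x$ nor on $g_y$.

\begin{lemma}
\label{lem-single}
Let $M$ be a $2\times2$ matrix with $\|M\|<1$, let $u\in\SU$ be Haar distributed and let $0<s<1$. Then
$$
\EE\,\det(\one-uM)^{-1}=1\;,\qquad
\EE\,\Tr\,(\one-uM)^{-1}=2-\det M\;,\qquad
\EE\,\|(\one-uM)^{-1}\|^s\leq C_s\;.
$$
\end{lemma}

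\proof Recall that $\det(\one-Y)^{-1}=\sum_{k\geq0}\Tr\,\Sym^k(Y)$ for a matrix with $\|Y\|<1$. For $k\geq1$ the representation $\Sym^k$ of $\SU$ is irreducible and non-trivial, so it has mean zero. This proves the first claim. The second follows because $\Tr(\one-Y)^{-1}=1+(1-\det Y)\det(\one-Y)^{-1}$ for $2\times2$ matrices.

For the third claim one may assume $\|M\|\geq\frac12$. One has
$$
\|(\one-uM)^{-1}\|\leq\frac{2}{|\det(\one-uM)|}\;,\qquad\det(\one-uM)=1+\det M-\Tr(uM)\;.
$$
Now $u\mapsto\Tr(uM)$ is a linear function on $\SU={\mathbb S}^3\subset\RM^4$, with mean square $\frac12\Tr(M^*M)\geq\frac18$. Its real or its imaginary part is therefore given by a vector of length at least $\frac12$. A coordinate on ${\mathbb S}^3$ has a bounded density. Hence $|\det(\one-uM)|<\varepsilon$ has probability at most $C\varepsilon$.
\qed

\begin{proposi}
\label{prop-apriori}
Let $0<s<1$.

\noindent{\rm (i)} $\EE\|\Gamma(x,y)\|^s\leq C_s$. For finite $\Sigma$, the average of $\|\Gamma_{\Sigma\Sigma}\|^s$ over $(g_x)_{x\in\Sigma}$ alone is at most $C_s|\Sigma|^2$.

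\noindent{\rm (ii)} $(1-\|S\|^2)\;\EE\|\Gamma(x,y)\|^2\leq8\,\EE\|\Gamma(x,y)\|^s$.
\end{proposi}

\proof (i) Integrate \eqref{eq-twosite} first over $g_x$ and then over $g_y$, using Lemma~\ref{lem-single}. For $x=y$, use \eqref{eq-schur} instead. Summing over $x,y\in\Sigma$ gives the second claim.

(ii) This is a matrix version of an argument of Graf \cite{Gra}. For $Y=gS$ one has $\Gamma=(\one-Y)^{-1}g$ and
$$
(1-\|S\|^2)\,\Gamma\Gamma^*\;\leq\;(\one-Y)^{-1}(\one-YY^*)(\one-Y^*)^{-1}\;=\;(\one-Y)^{-1}+(\one-Y^*)^{-1}-\one\;.
$$
The block of $(\one-Y)^{-1}$ at $(x,x)$ is $(\one-g_xM^{\{x\}})^{-1}$. Let $\EE_x$ be the average over $g_x$. Then Lemma~\ref{lem-single} gives
$$
(1-\|S\|^2)\sum_y\EE_x\,\Tr\,\Gamma(x,y)^*\Gamma(x,y)\;\leq\;2-2\,\Re e\det M^{\{x\}}\;\leq\;4\;.
$$
By \eqref{eq-schur}, $\Gamma(x,y)=\Gamma(x,x)t_y$, where $t_y$ is independent of $g_x$ and $t_x=\one$. Set
$$
\Phi\;=\;(1-\|S\|^2)\,\EE_x\,\Gamma(x,x)^*\Gamma(x,x)\;.
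$$
The previous bound says that $\sum_y\Tr(t_y^*\Phi t_y)\leq4$. In particular $\Tr\,\Phi\leq4$. Consequently
$$
\Tr(t_y^*\Phi t_y)\;\leq\;4\min\{1,\|t_y\|^2\}\;\leq\;4\|t_y\|^s\;.
$$
Finally, $\|t_y\|\leq2\|\Gamma(x,y)\|$ by \eqref{eq-contr}.
\qed

\subsection{The percolation identity}

Let $\PM_p$ and $\EM_p$ refer to bond percolation on $\ZM^2$, each bond being open with probability $p$. A configuration defines a permutation $\sigma$ of $\XM$ by
$$
\sigma(x)=x^+\;\mbox{ if the bond of $x^+$ is closed}\;,\qquad
\sigma(x)=\overline{x^+}\;\mbox{ if it is open}\;.
$$
The orbits of $\sigma$ are called {\it hulls}. Let $\phi_p(x,y)$ be the probability that $x$ lies on the hull of $y$, and let $\chi(p)=\sum_x\phi_p(x,y)$ be the mean length of a hull. Let $\pi_p(r)$ be the probability that the hull of $y$ contains a site at distance $r$ from $y$. By symmetry, $\chi$ and $\pi_p$ do not depend on $y$.

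\begin{proposi}
\label{prop-perc}
{\rm \cite{GLR,BCC,Car}} Let $S=\rho\,e^{\theta J}Z$ with $0<\rho<1$ and $\theta\in\RM$, and set $p=\sin^2\theta$. For $x,y\in\Lambda\subset\XM$, let $N$ be the least $k\geq0$ such that $\sigma^k(y)=x$ and $y,\sigma(y),\ldots,\sigma^k(y)\in\Lambda$, with $N=\infty$ if there is none. Then
$$
\EE\,\|\Gamma^\Lambda(x,y)\|^2\;=\;\EM_p\,\rho^{2N}\;\leq\;\phi_p(x,y)\;.
$$
\end{proposi}

\proof Because of the series $\Gamma^\Lambda=\sum_k(gS_{\Lambda\Lambda})^kg\,\Pi_\Lambda$, it suffices to treat finite $\Lambda$. The series also shows that $\Gamma^\Lambda(x,y)$ is a real linear combination of elements of $\SU$. It is hence a real multiple of such an element, and its squared norm is its determinant.

Now give each bond $b$ its own angle $\theta_b$, and set $\Ff=\EE\det\Gamma^\Lambda(x,y)$. The claim is that, as a function of one of the angles,
\begin{equation}
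\label{eq-affine}
\Ff(\theta_b)\;=\;\cos^2\theta_b\;\Ff(0)+\sin^2\theta_b\;\Ff(\tfrac\pi2)\;.
\end{equation}
The proof rephrases the singlet projection of \cite{GLR} in terms of representations.

Fix $g$ and the other angles. On the space $\CM^2\oplus\CM^2$ of the bond $b$, replace $e^{\theta_bJ}$ by an arbitrary $4\times4$ matrix $Y$ with $\|Y\|\leq1$. Let $f(Y)$ be the resulting value of $\det\Gamma^\Lambda(x,y)$. The matrix $(g^*-S)_{\Lambda\Lambda}$ has the form $Y_0-Y_1YY_2$ and is invertible for all such $Y$. By Jacobi's formula, $f(Y)$ is, up to a sign, a minor of this matrix divided by its determinant.

The numerator is a linear combination of minors of $Y$, that is, of matrix coefficients of the exterior powers $\Alt^j(Y)$, $0\leq j\leq4$. The denominator is a multiple of $\det(\one-DY)$ with $D=Y_2Y_0^{-1}Y_1$. It has no zero for $\|Y\|\leq1$, so that $\|D\|<1$. Expanding its inverse as in Lemma~\ref{lem-single} shows that $f$ is a uniformly convergent sum of matrix coefficients of the representations $\Sym^k(\CM^4)\otimes\Alt^j(\CM^4)$. Call $k+j$ the degree.

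Let $\kappa,\kappa'\in\SU\times\SU$ act on the two sites of $b$, and trivially elsewhere. Replacing $Y$ by $\kappa Y\kappa'$ changes $S$ to $\kappa S\kappa''$, where $\kappa''=Z^*\kappa'Z$. It thus changes $\Gamma^\Lambda$ to $\kappa''^*\tilde\Gamma^\Lambda\kappa^*$, where $\tilde\Gamma^\Lambda$ is formed with $\kappa''g\kappa$ instead of $g$. This affects neither the determinants of the blocks nor the law of $g$. Hence $\Ff(\theta_b)=\EE\bar f(\theta_b)$, where $\bar f(\theta_b)$ is the Haar average of $f(\kappa e^{\theta_bJ}\kappa')$. The function $\bar f$ is a sum of matrix coefficients of $e^{\theta_bJ}$ between vectors which are invariant under $\SU\times\SU$.

The spaces $\Sym^k(\CM^2)$ are irreducible under $\SU$. Therefore $\Sym^k(\CM^2)\otimes\Alt^j(\CM^2)$ contains a non-zero invariant vector only for $(k,j)=(0,0),(0,2),(1,1)$, that is, in degrees $0$ and $2$. Invariant vectors of $\SU\times\SU$ thus have degree $0$, $2$ or $4$. On these degrees $e^{\theta_bJ}$ has frequencies in $\{0,\pm2,\pm4\}$.

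Let $v$ be an invariant vector of degree $4$. Its component of frequency $\pm4$ lies in the degree $4$ part of $\Sym(E_\pm)\otimes\Alt(E_\pm)$, where $E_\pm=\Ker(J\mp\imath)\cong\CM^2$. This component is invariant under the diagonal $\SU$, which commutes with $J$. It therefore vanishes. So $\bar f$ only has the frequencies $0$ and $\pm2$. It is also even, because ${\rm diag}(\one,-\one)\in\SU\times\SU$ conjugates $J$ to $-J$. This proves \eqref{eq-affine}.

Applying \eqref{eq-affine} to each of the finitely many relevant bonds expresses $\Ff$ as an average over percolation configurations, with $\theta_b=\frac\pi2$ on open bonds and $\theta_b=0$ on closed ones. In such a configuration $S|x\rangle=\pm\rho|\sigma(x)\rangle$. If $N=\infty$, then $\Gamma^\Lambda(x,y)=0$. If $N<\infty$ and the hull of $y$ leaves $\Lambda$, then $\Gamma^\Lambda(x,y)=\rho^Nu$ with $u\in\SU$. If $N<\infty$ and the hull is a cycle of length $l$ inside $\Lambda$, there is an additional factor $(\one-\rho^lh)^{-1}$ with a Haar distributed holonomy $h$. By Lemma~\ref{lem-single}, the mean determinant is $\rho^{2N}$ in all three cases.
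\qed

\section{A mobility gap for all non-critical couplings}
\label{sec-gap}

Let $p\neq\frac12$, and let $\xi(p)<\infty$ be the percolation correlation length of Appendix~\ref{sec-hulls}. Set
\begin{equation}
\label{eq-scales}
\xi_*=\xi(p)+2\;,\qquad L_p=\xi_*(\log\xi_*)^3\;,\qquad\delta_p=\frac{c_0}{L_p\sqrt{\chi(p)}}\;,
\end{equation}
where $c_0$ is a small universal constant, fixed in the next proof. Proposition~\ref{prop-hulls} gives
\begin{equation}
\label{eq-phibound}
\phi_p(x,y)\leq2e^{-|x-y|/\xi_*}\;,\qquad1\leq\chi(p)\leq C\xi_*^2\;.
\end{equation}

\begin{theo}
\label{theo-FM}
Let $p=\sin^2\theta\neq\frac12$. Let $S$ be any non-random operator of range one with $\|S\|<1$ and $\|S-e^{\theta J}Z\|\leq6\delta_p$. Then, with universal constants,
$$
\EE\,\|\Gamma(x,y)\|^{1/4}\;\leq\;C\,e^{-c|x-y|/L_p}\;.
$$
\end{theo}

\proof {\it Step 1: a finite volume criterion.} Fix $x$ and an integer $L\geq1$. Let $\Lambda$, $\Sigma$ and $\Lambda'$ be the sets of sites whose distance from $x$ is smaller than, equal to and larger than $L$. As $S$ has range one, $\Gamma^{\Sigma^c}=\Gamma^\Lambda\oplus\Gamma^{\Lambda'}$. For $y\in\Lambda'$, equation \eqref{eq-schur} gives
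$$
\Gamma(x,y)=Y_x\,\Gamma_{\Sigma\Sigma}\,Y'\;,\qquad
Y_x=\Pi_x\Gamma^\Lambda S\,\Pi_\Sigma\;,\qquad
Y'=\Pi_\Sigma S\,\Gamma^{\Lambda'}\Pi_y=(\Gamma_{\Sigma\Sigma})^{-1}\Gamma\,\Pi_y\;.
$$
The factors $Y_x$ and $Y'$ depend only on the variables in $\Lambda$ and in $\Lambda'$ respectively. By \eqref{eq-contr}, $\|Y'\|\leq2\|\Pi_\Sigma\Gamma\Pi_y\|$. Average first over the variables in $\Sigma$ by Proposition~\ref{prop-apriori}(i), and then use independence. As $|\Sigma|=32L$, this gives
\begin{equation}
\label{eq-SL}
\EE\|\Gamma(x,y)\|^{1/4}\;\leq\;C_1L^3\;\EE\|Y_x\|^{1/4}\;\max_{|x'-x|=L}\EE\|\Gamma(x',y)\|^{1/4}\;.
\end{equation}
Suppose that $C_1L^3\,\EE\|Y_x\|^{1/4}\leq e^{-1}$ for all $x$. Iterating \eqref{eq-SL}, and ending with Proposition~\ref{prop-apriori}(i), yields the bound $Ce^{-|x-y|/L}$. It remains to verify this hypothesis for some $L\leq CL_p$.

\vspace{.1cm}

{\it Step 2: transmission through one shell.} Let $m=\lceil C_2\log\xi_*\rceil$, with a universal $C_2\geq12$ to be chosen in Step 3. The other constants $C$ and $C_3$ in Steps 2 and 3 do not depend on $C_2$. Set
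$$
r=m\,\xi_*\;,\qquad\ell=\lceil mr\rceil+1\;,\qquad L=(m+1)\ell\;\leq\;Cm^3\xi_*\;.
$$
Introduce the boxes $\Lambda_k=\{y:|y-x|<k\ell\}$, so that $\Lambda=\Lambda_{m+1}$. For $1\leq k\leq m$, the shell $\Sigma_k=\Lambda_{k+1}\setminus\Lambda_k$ has the transmission operator
$$
t_k\;=\;\Pi_{\Lambda_k}S\,\Gamma^{\Sigma_k}S\,\Pi_{\Lambda_{k+1}^c}\;.
$$
The $t_k$ are independent random variables. Each is a block of $M^{\Sigma_k^c}$, so $\|t_k\|\leq1$.

Let $\Gamma_0^{\Sigma_k}$ be formed with $S_0=(1-\delta_p)e^{\theta J}Z$ in place of $S$. Let $w$ be the multiplication by $e^{|y-x|/r}$. Splitting the sum at distance $r$ and using \eqref{eq-phibound},
$$
\sum_{y'}\phi_p(y',y)\,e^{2|y'-y|/r}\;\leq\;e^2\chi(p)+C\xi_*^2e^{-m/4}\;\leq\;C\chi(p)\;.
$$
By Proposition~\ref{prop-perc}, the squared Hilbert-Schmidt norm of $w^{-1}\Gamma_0^{\Sigma_k}w$ thus has mean at most $CL^2\chi(p)$. With probability at least $\frac12$ one therefore has
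$$
\|w^{-1}\Gamma_0^{\Sigma_k}w\|\;\leq\;C_3L\sqrt{\chi(p)}\;.
$$
Since $S-S_0$ has range one and norm at most $7\delta_p$, one also has $\|w^{-1}(S-S_0)w\|\leq C\delta_p$. Once $C_2$ is fixed, $L/L_p$ is bounded by a universal constant. So $c_0$ can be chosen such that $\delta_p\leq\frac1{12}$ and the product of the last two bounds is at most $\frac12$. The resolvent identity then gives $\|w^{-1}\Gamma^{\Sigma_k}w\|\leq2C_3L\sqrt{\chi(p)}$.

Only the block of $\Gamma^{\Sigma_k}$ between the distances $k\ell$ and $(k+1)\ell-1$ from $x$ enters $t_k$. As $(\ell-1)/r\geq m$, it follows that
\begin{equation}
\label{eq-shell}
\|t_k\|\;\leq\;CL\sqrt{\chi(p)}\;e^{-m}\qquad\mbox{with probability at least }\tfrac12\;.
\end{equation}

{\it Step 3: one good shell suffices.} Apply the resolvent identity to the decompositions $\Lambda=\Lambda_{k+1}\cup(\Lambda\setminus\Lambda_{k+1})$ and $\Lambda_{k+1}=\Lambda_k\cup\Sigma_k$. For every $1\leq k\leq m$ this gives
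$$
Y_x\;=\;\Pi_x\Gamma^{\Lambda_{k+1}}S\,\Pi_{\Lambda_{k+1}^c}(\one+\Gamma^\Lambda S)\Pi_\Sigma
\;=\;\Pi_x\Gamma^{\Lambda_{k+1}}\,t_k\,(\one+\Gamma^\Lambda S)\Pi_\Sigma\;.
$$
Hence $\|Y_x\|\leq Q^2\min_k\|t_k\|$, where $Q=1+\sum_{k\leq m+1}\|\Gamma^{\Lambda_k}\|$. By Proposition~\ref{prop-apriori}(i), $\EE\,Q^{3/4}\leq CmL^4$. H\"older's inequality, the independence of the $t_k$ and \eqref{eq-shell} now imply
$$
L^3\,\EE\|Y_x\|^{1/4}\;\leq\;CL^3(mL^4)^{2/3}\Big(2^{-m}+\big(L\sqrt{\chi(p)}\,e^{-m}\big)^{3/4}\Big)^{1/3}\;\leq\;C(m\xi_*)^C\,2^{-m/3}\;.
$$
Because $\xi_*\leq e^{m/C_2}$ and $m\geq C_2\log2$, the r.h.s.\ is smaller than $(eC_1)^{-1}$ if $C_2$ is large enough. This verifies the hypothesis of Step 1.
\qed

For the Fermi projection, the resolvent is also needed away from the real axis. Let $\eta\geq\eta_0>0$, and let $x,y$ lie in different cells. Then
\begin{equation}
\label{eq-CT}
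\|G(\imath\eta)(x,y)\|\;\leq\;C\,\eta^{-2}e^{-\mu|x-y|}
\end{equation}
for every $g$ for which $V$ is defined. The constants $C$ and $\mu>0$ depend only on $\eta_0$ and on a bound for $\lambda+\|B\|$. Indeed, functions of $X_1,X_2$ commute with $V$ and the hopping is bounded, so the Combes-Thomas argument gives the bound $2\eta^{-1}e^{-\mu|x-y|}$. The second factor $\eta^{-1}$ comes from $G(\imath\eta)=(V-\imath\eta)^{-1}\big(\one-(\imath\lambda J+B)G(\imath\eta)\big)$.

\begin{theo}
\label{theo-DL}
Let $\lambda\geq0$, $\lambda\neq\lambda_\pm$ and $p=p(\lambda)$. Let $H=H_\lambda+B$ with a perturbation satisfying $\|B\|\leq\delta_p$, and let $I=(-\delta_p,\delta_p)$.

\noindent{\rm (i)} With the supremum taken over all Borel functions $|f|\leq1$ vanishing outside $I$,
$$
\EE\,\sup_f\|f(H)(x,y)\|\;\leq\;C_\lambda\,e^{-c|x-y|/L_p}\;.
$$
In particular, the spectrum of $H$ in $I$ is almost surely pure point.

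\noindent{\rm (ii)} Almost surely $0$ is not an eigenvalue of $H$. The spectral projection $P$ of $H$ on $(-\infty,0]$ satisfies $\EE\|P(x,y)\|\leq C_\lambda e^{-\mu_\lambda|x-y|}$, with $\mu_\lambda>0$.

\noindent{\rm (iii)} The bound in {\rm (i)} also holds for the network $U=g\,e^{\theta J}Z$ with $\sin^2\theta=p$, if $I$ is replaced by the arc $\{e^{\imath\varphi}:|\varphi|<\delta_p\}$.
\end{theo}

\proof If $B$ is random, condition on it. Let $z=E+\imath\eta$ with $E\in I$ and $0<\eta\leq\delta_p$. By Proposition~\ref{prop-cayley}, Theorem~\ref{theo-FM} applies and $1-\|S\|^2\geq c_\lambda\eta$. Together with Proposition~\ref{prop-apriori}(ii) and \eqref{eq-compare}, this gives
\begin{equation}
\label{eq-Gbounds}
\EE\|G(z)(x,y)\|^{1/4}+\eta\,\EE\|G(z)(x,y)\|^2\;\leq\;C_\lambda\,e^{-c|x-y|/L_p}\;.
\end{equation}

(i) For continuous $f$ with compact support in $I$, the operator $f(H)$ is the limit as $\eta\downarrow0$ of $\frac\eta\pi\int f(E)\,G(E+\imath\eta)G(E+\imath\eta)^*\,dE$. Therefore
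$$
\|f(H)(x,y)\|\;\leq\;\liminf_{\eta\downarrow0}\frac\eta\pi\int_IdE\sum_{x'}\|G(E+\imath\eta)(x,x')\|\,\|G(E+\imath\eta)(y,x')\|\;.
$$
The r.h.s.\ does not depend on $f$. By the regularity of spectral measures, the inequality extends to Borel functions. Fatou's lemma, the Cauchy-Schwarz inequality and \eqref{eq-Gbounds} give the stated bound. Pure point spectrum follows from the RAGE theorem \cite{AW}.

(ii) The projection on $\Ker(H)$ is the strong limit of $-\imath\eta\,G(\imath\eta)$. Its matrix elements vanish almost surely by \eqref{eq-Gbounds}. Hence, for $x\neq y$,
\begin{equation}
\label{eq-P}
P(x,y)\;=\;-\frac1{2\pi}\int_0^\infty d\eta\,\big(G(\imath\eta)+G(\imath\eta)^*\big)(x,y)\;.
\end{equation}
For $\eta\leq\delta_p$, use $\|G(\imath\eta)(x,y)\|\leq\eta^{-3/4}\|G(\imath\eta)(x,y)\|^{1/4}$ and \eqref{eq-Gbounds}. For $\eta\geq\delta_p$, use \eqref{eq-CT}.

(iii) Take $S=\rho\,e^{-\imath\varphi}e^{\theta J}Z$ with $\rho\uparrow1$. Then $(1-\rho^2)\Gamma\Gamma^*=(1-\rho^2)|\one-\rho e^{-\imath\varphi}U|^{-2}$ is the Poisson kernel of the disc, evaluated at $U$. The argument for (i) applies with this kernel.
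\qed

\section{Plateau values from a flux tube}
\label{sec-index}

A perturbation $B$ is called ergodic if its law is invariant and ergodic under the translations of $\ZM^2$. This includes all non-random translation invariant $B$.

\begin{theo}
\label{theo-index}
Let $\lambda\geq0$ and $\lambda\neq\lambda_\pm$. Let $B$ be an ergodic perturbation with $\|B\|\leq\delta_{p(\lambda)}$, and let $P$ be the Fermi projection of $H_\lambda+B$. Then $T=PFP$ is almost surely a Fredholm operator. There is a fixed number $\nu\in\{2,-2\}$ such that, almost surely,
$$
\Ind(T)\;=\;\left\{\begin{array}{ll}\nu\;,&\lambda_-<\lambda<\lambda_+\;,\\0\;,&\lambda<\lambda_-\mbox{ or }\lambda>\lambda_+\;.\end{array}\right.
$$
\end{theo}

\proof {\it Step 1: constancy.} The Fredholm property follows from Theorem~\ref{theo-DL}(ii) and Proposition~\ref{prop-cont}. Translating the disorder amounts to moving the center of $F$, which changes $F$ by a compact operator. By ergodicity, the index is almost surely constant.

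Now consider $H_\lambda+tB$ for $t\in[0,1]$. For each $t_0$, the point $0$ is almost surely not an eigenvalue at $t_0$. Hence the Fermi projections converge strongly as $t\to t_0$. Their decay is uniform in $t$, so Proposition~\ref{prop-cont} shows that the almost sure index is continuous in $t$. It is thus equal to its value at $B=0$.

Choosing $B=\imath(\lambda'-\lambda)J$ shows that this value is locally constant in $\lambda\neq\lambda_\pm$. It remains to compute it for $\lambda=0$, for large $\lambda$ and for $\lambda=1$.

\vspace{.1cm}

{\it Step 2: the outer intervals.} For $\lambda=0$, the projection $P$ commutes with $F$ and the index vanishes.

For $\lambda\geq3$ and all $\eta>0$, equation \eqref{eq-peta} shows that $p_\eta\leq p(\lambda)\leq p(3)<\frac12$. Moreover, $\|G_0\|\leq(1+\eta)^{-1}$. Equation \eqref{eq-GGamma}, Proposition~\ref{prop-perc} and \eqref{eq-phibound} then give
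$$
\EE\|G(\imath\eta)(x,y)\|\;\leq\;C(1+\eta)^{-2}e^{-c|x-y|}\;,\qquad|x-y|\geq2\;.
$$
By \eqref{eq-P}, $\EE\|P(x,y)\|$ decays exponentially, uniformly in $\lambda\geq3$.

As $\lambda\to\infty$, the operator $\lambda^{-1}H_\lambda$ converges to $\imath J$ in the strong resolvent sense. So $P$ converges strongly to $P_\infty=\frac12(\one-\imath J)$. On each bond, $P_\infty$ and $FP_\infty F^*$ are finite-dimensional projections of equal rank. Hence $\Ind(P_\infty FP_\infty)=0$ by \eqref{eq-ASS}. Proposition~\ref{prop-cont} shows that the index vanishes for large $\lambda$.

\vspace{.1cm}

{\it Step 3: removing the disorder at $\lambda=1$.} Attach to $x=(n,j)$ the face of $\ZM^2$ with center $n+\frac12(d_j+d_{j+1})$. The operator $JZ$ permutes the four sites of each face cyclically, up to signs whose product is $1$. The operator $Z$ moves each site to an adjacent face.

For $\lambda=1$ and $z=\imath\eta$, one has $S=aZ+bJZ$, and \eqref{eq-ab} gives
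$$
\frac{|a|}{1-b}=\frac{\eta}{2+\eta}\;,\qquad\frac1{1-b}\leq\frac{5}{2\eta}\quad\mbox{ for }\eta\leq1\;.
$$
The operator $\Gamma_1=(g^*-bJZ)^{-1}$ is a direct sum over faces, with norm at most $(1-b)^{-1}$. Suppose that the faces of $x$ and $y$ are at distance $d\geq1$. Then only the terms with $k\geq d$ of the series $\Gamma=\sum_k\Gamma_1(aZ\Gamma_1)^k$ contribute to $\Gamma(x,y)$. Hence
$$
\|\Gamma(x,y)\|\;\leq\;5\eta^{-1}(\eta/2)^d\;\leq\;5\cdot2^{-d}\;,\qquad0<\eta\leq1\;.
$$
Combining this with \eqref{eq-compare}, \eqref{eq-CT} and \eqref{eq-P} gives the deterministic bound
\begin{equation}
\label{eq-uniform}
\|P(x,y)\|\;\leq\;Ce^{-c|x-y|}\;.
\end{equation}
It holds for {\it every} $g$ for which $V$ is defined and $0$ is not an eigenvalue of $H_1$.

Let $g^0_{(n,j)}=-\one$ for $j=0$ and $g^0_{(n,j)}=\one$ otherwise. For this configuration $W^4=-\one$, so that $V$ is bounded. Furthermore $H_1=h\otimes\one_2$, where $h$ is a periodic, purely imaginary operator on $\ell^2(\XM)$. Step 4 shows that $h$ is invertible.

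Every neighborhood of $g^0$ in the product topology has positive probability. So there are configurations $g^{(k)}\to g^0$ for which \eqref{eq-uniform} holds and the index takes its almost sure value. Their Hamiltonians converge on finitely supported vectors, and hence their Fermi projections converge strongly. By Proposition~\ref{prop-cont}, the almost sure index at $\lambda=1$ equals $2\,\Ind(P^0FP^0)$, where $P^0$ is the Fermi projection of $h$.

\vspace{.1cm}

{\it Step 4: the flux tube.} Insert a flux $\alpha$ through the face with center $(\frac12,\frac12)$, in the Aharonov-Bohm gauge of \cite{DS}. To this end, let $\vartheta_x\in(-\pi,\pi)$ be the argument of $F(x)\overline{F(\bar x)}$. Let $J_\alpha$ be obtained by multiplying each $J(x,\bar x)$ by $e^{\imath\alpha\vartheta_x}$, and set $h_\alpha=\imath J_\alpha+V$ on $\ell^2(\XM)$. Then $h_\alpha-h$ is compact, and
$$
h_{\alpha+1}=Fh_\alpha F^*\;,\qquad\overline{h_\alpha}=-h_{-\alpha}\;.
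$$
As $J_\alpha^2=-\one$, the computation \eqref{eq-factor} at $z=0$ reads
$$
(\one+W)\,h_\alpha\;=\;\imath\,Z\,(\one-g^0J_\alpha Z)\,Z^*\,(J_\alpha-\one)\;.
$$
The factors $\one+W$ and $J_\alpha-\one$ are invertible. The operator $g^0J_\alpha Z$ is a direct sum over faces of cyclic shifts of length $4$. Their holonomy is $-1$, except on the face carrying the flux, where it is $-e^{\pm2\pi\imath\alpha}$. Hence $h_\alpha$ is invertible for $\alpha\in[0,1]\setminus\{\frac12\}$, and $\Ker(h_{1/2})$ is one-dimensional.

Since $h_{1-\alpha}=-F\overline{h_\alpha}F^*$, the simple eigenvalue which vanishes at $\alpha=\frac12$ is an odd function of $\alpha-\frac12$. It has no other zero, so it changes sign. The spectral flow is therefore $\pm1$, and Theorem~\ref{theo-flow} gives $|\Ind(P^0FP^0)|=1$.
\qed

\noindent{\bf Remark} The perturbation $B$ may break the particle-hole symmetry. In that case $H_\lambda+B$ is a quantum Hall Hamiltonian in Class A. Theorems~\ref{theo-DL} and \ref{theo-index} show that its plateaux cover all $\lambda$ outside two intervals, which shrink to $\lambda_\pm$ as $\|B\|\to0$. Nothing is claimed inside these intervals.
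\hfill$\diamond$

\section{Behavior at the transitions}
\label{sec-critical}

In this section $B=0$. For $0<s\leq2$, define the localization length $\xi_s(\lambda)\in[0,\infty]$ at the Fermi level by
$$
\frac1{\xi_s(\lambda)}\;=\;-\limsup_{|n|\to\infty}\frac1{|n|}\,\log\,\limsup_{\eta\downarrow0}\;\EE\,\|G(\imath\eta)(n,0)\|^s\;.
$$

\begin{theo}
\label{theo-length}
For all $\lambda>0$ and $0<s\leq2$, one has
$$
\xi(p(\lambda))\;\leq\;\xi_s(\lambda)\;\leq\;\tfrac2s\,\xi(p(\lambda))\;.
$$
In particular, $\xi_2(\lambda)=\xi(p(\lambda))$, and $\xi_s(\lambda)$ is infinite if and only if $\lambda=\lambda_\pm$.
\end{theo}

\proof By \eqref{eq-compare}, one may replace $G$ by $\Gamma$ in the definition. As $\eta\downarrow0$, one has $\rho\to1$ and $p_\eta\to p=p(\lambda)$. The hull of $y$ is $\PM_p$-almost surely finite. Events concerning hulls of bounded length involve finitely many bonds, so their probabilities are continuous in $p$. Proposition~\ref{prop-perc} therefore implies
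$$
\lim_{\eta\downarrow0}\EE\|\Gamma(x,y)\|^2\;=\;\phi_p(x,y)\;.
$$
Since $\sum_{|x-y|=r}\phi_p(x,y)\geq\pi_p(r)$, Proposition~\ref{prop-hulls} shows that $\xi_2(\lambda)=\xi(p)$. The upper bound on $\xi_s$ follows from Jensen's inequality.

For the lower bound, note that all three factors in \eqref{eq-twosite} are real multiples of elements of $\SU$. Their squared norms are thus their determinants. Integrating over $g_x$ and then over $g_y$ by Lemma~\ref{lem-single} gives $\EE\|\Gamma(x,y)\|^2=\EE\|t\|^2$. As $\|t\|\leq\min\{1,4\|\Gamma(x,y)\|\}$, it follows that $\EE\|\Gamma(x,y)\|^2\leq4^s\,\EE\|\Gamma(x,y)\|^s$.
\qed

\noindent{\bf Remark} The function $p(\lambda)$ crosses $\frac12$ with non-zero slope. By Kesten's bounds \cite{Kes2}, $\xi_s(\lambda)$ thus lies between two negative powers of $|\lambda-\lambda_\pm|$ near the transitions. Suppose that bond percolation on $\ZM^2$ has the exponents known for site percolation on the triangular lattice \cite{SW}, namely $\xi=|p-\frac12|^{-4/3+o(1)}$ and $\chi=\xi^{3/2+o(1)}$. Then Theorems~\ref{theo-length} and \ref{theo-DL} give
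$$
\xi_s(\lambda)=|\lambda-\lambda_\pm|^{-4/3+o(1)}\;,\qquad\delta_{p(\lambda)}=|\lambda-\lambda_\pm|^{7/3+o(1)}\;,
$$
in agreement with \cite{GLR}. Conformal invariance on $\ZM^2$ has been claimed in a recent preprint, as reported in \cite{ARPS}. None of the theorems above or below depends on it.
\hfill$\diamond$

\vspace{.2cm}

It remains to show that the divergence of $\xi_s$ is accompanied by transport.

\begin{theo}
\label{theo-deloc}
Let $\lambda=\lambda_\pm$, and let $f\in C_c^\infty(\RM)$ be equal to $1$ near $0$. For $q>5$ set
$$
M_q(t)\;=\;\EE\sum_{n\in\ZM^2}|n|^q\,\big\|\big(e^{-\imath tH_\lambda}f(H_\lambda)\big)(n,0)\big\|^2\;.
$$
Then
$$
\limsup_{t\to\infty}\frac{\log M_q(t)}{\log t}\;\geq\;\frac{q-5}2\;.
$$
\end{theo}

\proof Fix a site $y$. Let $r$ be large and take $\eta=r^{-2}$. If the hull of $y$ reaches distance $r$, it first does so within $16r^2$ steps, and this event involves at most $Cr^2$ bonds. By \eqref{eq-peta}, $\rho^2\geq1-C\eta$ and $|p_\eta-\frac12|\leq C\eta^2$. So $\rho^{32r^2}\geq c$, and on these bonds the density of $\PM_{p_\eta}$ with respect to $\PM_{1/2}$ is at least $c$. Proposition~\ref{prop-perc} gives $\sum_{|x-y|=r}\EE\|\Gamma(x,y)\|^2\geq c\,\pi_{1/2}(r)$. By \eqref{eq-compare} and translation invariance,
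\begin{equation}
\label{eq-lower}
\sum_{|n|\geq r-2}\EE\,\|G(\imath\eta)(n,0)\|^2\;\geq\;c\,\pi_{1/2}(r)\;.
\end{equation}

Introduce the seminorm $\|Y\|_{(q)}=\big(\EE\sum_n|n|^q\|Y(n,0)\|^2\big)^{1/2}$. The operators $X_1,X_2$ commute with $V$, and their iterated commutators with $J$ are bounded. By Duhamel's formula, the $k$-fold commutators of $e^{-\imath tH_\lambda}$ with $X_j$ have norm at most $C_k(1+|t|)^k$. Fourier inversion then shows that, for any integer $k\geq q/2$, the quantity $\|\psi(H_\lambda)\|_{(q)}$ is bounded by a multiple of the Sobolev norm of order $k+1$ of the function $\psi$.

This has two consequences. The function $M_q$ is locally bounded. Moreover, the functions $\psi_\eta(E)=(1-f(E))(E-\imath\eta)^{-1}$ satisfy $\|\psi_\eta(H_\lambda)\|_{(q)}\leq C$, uniformly in $\eta\in(0,1]$.

If the theorem fails, then $M_q(t)\leq C(1+t)^\gamma$ for all $t\geq0$ and some $0\leq\gamma<\frac{q-5}2$. From
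$$
G(\imath\eta)\;=\;\imath\int_0^\infty dt\;e^{-\eta t}e^{-\imath tH_\lambda}f(H_\lambda)\;+\;\psi_\eta(H_\lambda)
$$
one obtains $\|G(\imath\eta)\|_{(q)}^2\leq C\eta^{-2-\gamma}$. Inserting this in \eqref{eq-lower} gives $\pi_{1/2}(r)\leq Cr^{4+2\gamma-q}$, which is summable in $r$. This contradicts Proposition~\ref{prop-hulls}(iii).
\qed

\appendix

\section{Hulls of bond percolation}
\label{sec-hulls}

The following facts are standard, see \cite{Kes} and \cite[Chapters 6 and 11]{Gri}. Let $\tau_p(n,m)$ be the probability that $n$ and $m$ are joined by an open path.

\begin{itemize}
\item For $p\leq\frac12$, all open clusters are almost surely finite.
\item For $p<\frac12$, the limit $1/\xi(p)=-\lim_{k}k^{-1}\log\tau_p(0,ke_1)$ exists and is positive. One has $\tau_p(n,m)\leq e^{-|n-m|/\xi(p)}$, and $\xi(p)$ increases to $\infty$ as $p\uparrow\frac12$.
\item The duals of the closed bonds form a bond percolation with parameter $1-p$.
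\end{itemize}
Set $\xi(\frac12)=\infty$, and $\xi(p)=\xi(1-p)$ for $p>\frac12$. Note that $\xi(0)=\xi(1)=0$.

\begin{proposi}
\label{prop-hulls}
{\rm (i)} All hulls are almost surely finite, and $\phi_p(x,y)\leq e^{-(|x-y|-1)/\xi(p)}$ for $|x-y|\geq2$.

\noindent{\rm (ii)} $\limsup_{r\to\infty}r^{-1}\log\pi_p(r)\geq-1/\xi(p)$.

\noindent{\rm (iii)} $\sum_r\pi_{1/2}(r)=\infty$.
\end{proposi}

\proof View the site $(n,j)$ as the corner formed by the vertex $n$ and the face with center $n+\frac12(d_j+d_{j+1})$. A step of $\sigma$ either keeps the face and moves the vertex along an open bond, or keeps the vertex and moves the face across a closed bond. So the vertices of a hull lie in one open cluster and its faces lie in one dual cluster. Using the former for $p\leq\frac12$ and the latter for $p\geq\frac12$ proves (i).

The hulls of a finite open cluster are the boundary walks of the faces of this connected plane graph. In particular, its outer boundary is a single hull. Suppose that the cluster meets the horizontal axis, and let $k_-e_1$ and $k_+e_1$ be its leftmost and rightmost vertices there. The two rays issuing outward from them avoid the cluster. Hence the corners $(k_-e_1,2)$ and $(k_+e_1,0)$ both lie on the outer boundary.

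Summing over the value of $k_-\leq0$ gives $\tau_p(0,ke_1)\leq\sum_{r\geq k}\pi_p(r)$ for $p\leq\frac12$. For $p>\frac12$, the same argument for dual clusters gives $\tau_{1-p}(0,ke_1)\leq\sum_{r\geq k-1}\pi_p(r)$. This proves (ii) for $p\neq\frac12$.

At $p=\frac12$ there is no infinite dual cluster, so almost surely infinitely many open circuits surround the origin. As open clusters are finite, these circuits belong to infinitely many clusters, each with $k_-<0<k_+$. Thus, for infinitely many $k$, the hull of $(ke_1,0)$ reaches distance $k$. The Borel-Cantelli lemma gives (iii), and (iii) implies (ii) at $p=\frac12$.
\qed

\section{Continuity of the index and spectral flow}
\label{sec-appindex}

Let $P$ be a projection such that $FPF^*-P$ lies in the third Schatten class. Then $PFP$ is a Fredholm operator on the range of $P$, and by \cite{ASS}
\begin{equation}
\label{eq-ASS}
\Ind(PFP)\;=\;\Tr\,(FPF^*-P)^3\;.
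\end{equation}
The next statement is a variant of arguments in \cite{AG,RS}. The projections in it may also be non-random.

\begin{proposi}
\label{prop-cont}
Let $P_k$ be random projections on $\Hh$ with $\EE\|P_k(n,m)\|\leq Ce^{-\mu|n-m|}$, uniformly in $k$. Suppose that almost surely $P_k\to P$ strongly. Then $P_kFP_k$ and $PFP$ are almost surely Fredholm operators, and $\Ind(P_kFP_k)\to\Ind(PFP)$ in probability.
\end{proposi}

\proof One has $|F(n+v)-F(n)|\leq C|v|(1+|n|)^{-1}$. Decomposing a random operator $Y$ into its diagonals therefore gives, for the third Schatten norm,
$$
\EE\,\|FYF^*-Y\|_3\;\leq\;C\sum_{v\in\ZM^2}|v|\Big(\sum_{n\in\ZM^2}\frac{\EE\|Y(n+v,n)\|^3}{(1+|n|)^3}\Big)^{1/3}\;.
$$
The blocks of a projection have norm at most $1$. So the r.h.s.\ is finite for $Y=P_k$ and, by Fatou's lemma, for $Y=P$. For $Y=P_k-P$ it tends to $0$ by dominated convergence. Now apply \eqref{eq-ASS}.
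\qed

The last result is the abstract form of the Laughlin argument, due to Phillips \cite{Phi}. See \cite[Theorem 1 and Appendix A]{DS} for its use with flux tubes.

\begin{theo}
\label{theo-flow}
Let $\alpha\in[0,1]\mapsto h_\alpha$ be a norm continuous path of bounded self-adjoint operators. Suppose that $h_0$ is invertible, that $h_\alpha-h_0$ is compact, and that $h_1=Fh_0F^*$ for a unitary $F$. Let $P$ be the negative spectral projection of $h_0$. Then $PFP$ is a Fredholm operator, and $|\Ind(PFP)|$ is the modulus of the spectral flow of the path through $0$.
\end{theo}

\begin{thebibliography}{KHAC}

\bibitem[AG]{AG} M. Aizenman, G. M. Graf, {\sl Localization bounds for an electron gas}, J. Phys. A {\bf 31}, 6783 (1998).

\bibitem[AM]{AM} M. Aizenman, S. Molchanov, {\sl Localization at large disorder and at extreme energies: an elementary derivation}, Commun. Math. Phys. {\bf 157}, 245 (1993).

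\bibitem[ASFH]{ASFH} M. Aizenman, J. Schenker, R. Friedrich, D. Hundertmark, {\sl Finite-volume fractional-moment criteria for Anderson localization}, Commun. Math. Phys. {\bf 224}, 219 (2001).

\bibitem[AW]{AW} M. Aizenman, S. Warzel, {\sl Random Operators} (AMS, Providence, 2015).

\bibitem[ARPS]{ARPS} O. Angel, D. de la Riva, C. Panagiotis, Y. Shi, {\sl Continuity of the phase transition for long-range Bernoulli percolation with exponential decay on $\ZM^2$}, arXiv:2610.35233.

\bibitem[ABJ]{ABJ} J. Asch, O. Bourget, A. Joye, {\sl Dynamical localization of the Chalker-Coddington model far from transition}, J. Stat. Phys. {\bf 147}, 194 (2012).

\bibitem[ASS]{ASS} J. Avron, R. Seiler, B. Simon, {\sl The index of a pair of projections}, J. Funct. Anal. {\bf 120}, 220 (1994).

\bibitem[BCC]{BCC} E. J. Beamond, J. Cardy, J. T. Chalker, {\sl Quantum and classical localisation, the spin quantum Hall effect and generalisations}, Phys. Rev. B {\bf 65}, 214301 (2002).

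\bibitem[BES]{BES} J. Bellissard, A. van Elst, H. Schulz-Baldes, {\sl The noncommutative geometry of the quantum Hall effect}, J. Math. Phys. {\bf 35}, 5373 (1994).

\bibitem[Car]{Car} J. Cardy, {\sl Network models in class C on arbitrary graphs}, Commun. Math. Phys. {\bf 258}, 87 (2005).

\bibitem[CC]{CC} J. T. Chalker, P. D. Coddington, {\sl Percolation, quantum tunnelling and the integer Hall effect}, J. Phys. C {\bf 21}, 2665 (1988).

\bibitem[DDS]{DDS} G. De Nittis, M. Drabkin, H. Schulz-Baldes, {\sl Localization and Chern numbers for weakly disordered BdG operators}, Markov Process. Related Fields {\bf 21}, 463 (2015).

\bibitem[DS]{DS} G. De Nittis, H. Schulz-Baldes, {\sl Spectral flows associated to flux tubes}, Ann. Henri Poincar\'e {\bf 17}, 1 (2016), arXiv:1405.2054.

\bibitem[DS2]{DS2} G. De Nittis, H. Schulz-Baldes, {\sl The non-commutative topology of two-dimensional dirty superconductors}, arXiv:1705.04158.

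\bibitem[FS]{FS} J. Fr\"ohlich, T. Spencer, {\sl Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Commun. Math. Phys. {\bf 88}, 151 (1983).

\bibitem[GKS]{GKS} F. Germinet, A. Klein, J. Schenker, {\sl Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math. {\bf 166}, 215 (2007).

\bibitem[Gra]{Gra} G. M. Graf, {\sl Anderson localization and the space-time characteristic of continuum states}, J. Stat. Phys. {\bf 75}, 337 (1994).

\bibitem[Gri]{Gri} G. Grimmett, {\sl Percolation}, 2nd edition (Springer, Berlin, 1999).

\bibitem[GLR]{GLR} I. A. Gruzberg, A. W. W. Ludwig, N. Read, {\sl Exact exponents for the spin quantum Hall transition}, Phys. Rev. Lett. {\bf 82}, 4524 (1999).

\bibitem[HJS]{HJS} E. Hamza, A. Joye, G. Stolz, {\sl Dynamical localization for unitary Anderson models}, Math. Phys. Anal. Geom. {\bf 12}, 381 (2009).

\bibitem[KHAC]{KHAC} V. Kagalovsky, B. Horovitz, Y. Avishai, J. T. Chalker, {\sl Quantum Hall plateau transitions in disordered superconductors}, Phys. Rev. Lett. {\bf 82}, 3516 (1999).

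\bibitem[Kes]{Kes} H. Kesten, {\sl The critical probability of bond percolation on the square lattice equals $1/2$}, Commun. Math. Phys. {\bf 74}, 41 (1980).

\bibitem[Kes2]{Kes2} H. Kesten, {\sl Scaling relations for 2D-percolation}, Commun. Math. Phys. {\bf 109}, 109 (1987).

\bibitem[MEM]{MEM} A. D. Mirlin, F. Evers, A. Mildenberger, {\sl Wavefunction statistics and multifractality at the spin quantum Hall transition}, J. Phys. A {\bf 36}, 3255 (2003).

\bibitem[PRR]{PRR} G. Panati, C. Rojas-Molina, V. Rossi, {\sl Dynamical delocalization in disordered 2D Chern insulators}, arXiv:2604.27194.

\bibitem[Phi]{Phi} J. Phillips, {\sl Spectral flow in type I and II factors -- a new approach}, Fields Inst. Commun. {\bf 17}, 137 (1997).

\bibitem[RS]{RS} T. Richter, H. Schulz-Baldes, {\sl Homotopy arguments for quantized Hall conductivity}, J. Math. Phys. {\bf 42}, 3439 (2001).

\bibitem[SW]{SW} S. Smirnov, W. Werner, {\sl Critical exponents for two-dimensional percolation}, Math. Res. Lett. {\bf 8}, 729 (2001).

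\bibitem[TNKS]{TNKS} H. Topchyan, W. Nuding, A. Kl\"umper, A. Sedrakyan, {\sl Spin quantum Hall effect: the critical exponents}, arXiv:2608.00849.

\end{thebibliography}

\end{document}
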